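\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}

\title{An Active-Set Method with Near-Optimal Quantum Query Complexity for Linear and Convex Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We propose a quantum active-set method for linear programs with $m$ constraints and $d$ variables.
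We are motivated by a gap left open by Apers and Gribling: such a program requires $\Omega(\sqrt{md})$ quantum queries to its rows, while their best upper bound at high accuracy is about $\sqrt m\,d$.
Our method follows a randomly perturbed central path and reads only the constraints that come close to an enlarged copy of the current trust region.
We show that it reaches accuracy $\eps$ with $\Ot(\sqrt{md}\log(1/\eps))$ queries, which closes the gap up to logarithmic factors.
The same bound holds for general convex constraints when a query returns the description of one constraint.
As consequences, a maximum-weight matching in a bipartite graph with $d$ vertices, $m$ edges, and polynomially bounded integer weights can be found with $\Ot(\sqrt{md})$ quantum queries, or classically in $\Ot(\sqrt d)$ passes over the edges while retaining $\Ot(d)$ bits.
All of these bounds concern access to the input; we do not bound the computation between accesses.
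\end{abstract}

\section{Introduction}\label{sec.intro}
We study the convex optimization problem
\begin{equation}\label{eq.prob}
\begin{array}{rl}
\displaystyle\min_{x\in X} & f(x)\\
\text{subject to} & c_i(x)\leq 0\quad i=1,\dots,m,
\end{array}
\end{equation}
where $X:=[-1,1]^d$, the objective $f$ is linear, and each $c_i$ is convex.
Our main case is linear programming, in which every $c_i$ is affine and $m$ is much larger than $d$.
The objective is known, but the constraints must be obtained from an oracle that, given $i$, returns a description of $c_i$.
For a linear program this is called a \emph{row query}.

A classical algorithm needs $\Omega(m)$ queries, because a single unread constraint can change the solution.
A quantum algorithm may query in superposition and can do better.
Apers and Gribling~\cite{AG} gave a quantum interior-point method that reaches accuracy $\eps$ with $\sqrt m\,\mathrm{poly}(d,\log m,\log(1/\eps))$ row queries.
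They also observed that a cutting-plane method, with Grover search as its separation oracle, uses about $\sqrt m\,d$ row queries.
The known lower bound is $\Omega(\sqrt{md})$~\cite{AGGW,AG}, which is the cost of locating $d$ marked items among $m$.
Their work leaves open whether a linear program can be solved at this cost.
Two difficulties stand in the way.

The first is that the constraints that matter are not marked in advance.
Whether a constraint matters depends on the other constraints, and a cutting-plane method discovers them one after another.
Quantum search rewards the opposite behavior: finding $K$ items together costs about $\sqrt{mK}$, whereas finding them in $K$ separate searches can cost $K\sqrt m$.
If a method finds $K_k$ constraints in its $k$th search, then the target bound asks for
\begin{equation}\label{eq.budget}
\sum_k\sqrt{1+K_k}\;\lesssim\;\sqrt d .
\end{equation}
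Thus there can be only about $\sqrt d$ searches, and most of the constraints must be found in a few of them.

The second difficulty is that the known methods with about $\sqrt d$ iterations are interior-point methods, in which all $m$ constraints contribute to every step.
In~\cite{AG}, one approximation of the barrier Hessian already costs about $\sqrt{md}$ queries, which is the entire budget.
We need a central path that is determined exactly by a small and slowly changing set of constraints.

\section{Our Contribution}
We address both difficulties with an idea from the derivative-free method of Larson, Menickelly, and Zebiane~\cite{LMZ}.
Their method keeps its incumbents feasible and imposes a constraint in a subproblem when the constraint's model can reach zero on a region \emph{larger} than the trust region.
With trust-region radius $\Delta<1$, model gradient $G_i$, and $\sigma\in(0,1)$, their test is
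\begin{equation}\label{eq.lmz}
c_i(x)+\Delta^\sigma\|G_i\|_1\geq0 .
\end{equation}
The enlargement lets the estimate contain constraints before the trust region meets them.
They use this to identify the active set near a nondegenerate solution.
We use it along an entire path, to decide which constraints to read and when to read them.

\subsection{A Path That Depends on Few Constraints}
Our trust region is an ellipsoid $\{y+Eh:\|h\|_2\leq1\}$.
We choose $y$ and $E$ together, trading the objective against the volume of the ellipsoid and a penalty for each constraint that the ellipsoid approaches.
The penalty is exactly zero for distant constraints, so they can be omitted without any error.
As the weight on the objective varies, the solutions form a path that can be followed in $\Ot(\sqrt d\log(1/\eps))$ steps.

\subsection{Active-Set Estimation}
For a linear constraint $a^Ty\leq b$ with index $i$, our counterpart of~\eqref{eq.lmz} at iteration $k$ is
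\begin{equation}\label{eq.test}
a^Ty-b+e^{g_i+\delta_k}\|Ea\|_2\geq0 .
\end{equation}
The enlargement has two parts.
The shift $g_i$ is drawn at random once for each constraint.
It takes the place of a nondegeneracy assumption: it makes it unlikely that many constraints pass the test without affecting the path.
The margin $\delta_k$ grows with the largest power of two dividing $k$.
We prove that when this power is $2^\ell$, the expected number of new constraints is $\Ot(4^\ell)$.
Only a fraction $2^{-\ell-1}$ of the iterations are of this kind, and~\eqref{eq.budget} follows up to logarithmic factors.

\subsection{Theory and Consequences}
Our main result, Theorem~\ref{thm.main}, states that~\eqref{eq.prob} can be solved to accuracy $\eps$ with
\[
\Ot\big(\sqrt{md}\,\log(1/\eps)\big)
\]
quantum queries.
Throughout, $\Ot$ hides powers of $\log m$, $\log d$, and $\log\log(1/\eps)$.
By the lower bound, which we reprove as Proposition~\ref{prop.lower}, the quantum row-query complexity of linear programming is therefore $\widetilde\Theta(\sqrt{md})$ whenever $m\geq2d$ and $1/\mathrm{poly}(m)\leq\eps\leq1/4$.
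No nondegeneracy or sparsity is assumed.

Section~\ref{sec.related} discusses earlier work, and Section~\ref{sec.assumptions} specifies the model.
Section~\ref{sec.algorithm} states the method and proves it correct.
Section~\ref{sec.identification} bounds the cost of identifying the constraints.
Section~\ref{sec.consequences} treats exact feasibility, streaming, and matching.

\section{Related Work}\label{sec.related}
Quantum multiplicative-weights methods~\cite{BS,AGGW,BGJST} have a square-root dependence on $m$, but their cost is polynomial in $1/\eps$.
So is the cost of the method of Wang, Zhang, and Li~\cite{WZL} for minimizing a maximum of convex functions.
Among bounds for general linear programs that are polylogarithmic in $1/\eps$, the best known to us is the $\sqrt m\,d$ bound of~\cite{AG}.

The rate $\sqrt{md}$ is known for more structured tasks.
These include minimum spanning trees and shortest paths with nonnegative lengths~\cite{DHHM}, and constant-factor spectral approximation of graphs and matrices~\cite{AW,AG}.
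Blikstad et al.~\cite{BBEMN} attain $\Ot(d^{3/2})$ queries for bipartite matching in the adjacency-matrix model by a cutting-plane method.
There each possible constraint is known beforehand and only its presence is hidden, which is not the case in~\eqref{eq.prob}.

Several of our tools come from classical work.
Solving a linear program through a small random working set goes back to Clarkson~\cite{Clarkson}, and identification by an enlarged threshold has earlier roots in~\cite{FFK}.
Our path is a relative of the volumetric center of Vaidya~\cite{Vaidya} and the weighted central path of Lee and Sidford~\cite{LS}, who obtained about $\sqrt d$ iterations.
Its optimality condition is radial isotropy~\cite{Barthe,Forster}, and the convexity we use is the geodesic convexity familiar from covariance estimation~\cite{Wiesel}.
The schedule of about $4^\ell$ updates every $2^\ell$ steps comes from robust interior-point methods~\cite{CLS,LV}, where it controls the cost of maintaining a matrix inverse.
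Exponential perturbations of constraints were used by Kelner and Spielman~\cite{KS}, and the translation of an exponential density in Lemma~\ref{lem.count} is in the manner of Kalai and Vempala~\cite{KV}.

For streaming, Liu et al.~\cite{LSZZZ} solve linear programs in $\Ot(\sqrt d\log(1/\eps))$ passes with about $d^2$ space.
With $\Ot(d)$ space, they find a maximum-weight bipartite matching in $\Ot(\sqrt m)$ passes, and Assadi et al.~\cite{AJJST} find a maximum-cardinality one in $d^{3/4+o(1)}$ passes.
Corollary~\ref{cor.matching} needs only $\Ot(\sqrt d)$ passes, although, unlike those results, it does not account for the workspace used in computation.

Two features separate our method from these.
Its path gives weight exactly zero to distant constraints while remaining as short, up to logarithmic factors, as the Lee--Sidford path.
In addition, its analysis bounds the number of constraints that are \emph{about to} become active by the movement of those that are active.
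This is what allows them to be fetched early and in batches.

\section{Assumptions}\label{sec.assumptions}
We make two assumptions for the rest of the paper.
The first is a normalization.
Any feasible problem with a known bounding box and known Lipschitz and value bounds can be rescaled to satisfy it, and those bounds then enter only through $\log(1/\eps)$.

\begin{assumption}\label{assm.scale}
Problem~\eqref{eq.prob} is feasible.
The function $f$ is linear and each $c_i$ is convex.
On $X$, all of them take values in $[-1,1]$ and are $1$-Lipschitz with respect to $\|\cdot\|_\infty$.
\end{assumption}

The second is the usual quantum query model.

\begin{assumption}\label{assm.oracle}
The $c_i$ belong to a known finite family $\mathcal C$, whose members are named by bit strings.
A query applies the unitary $|i,z\rangle\mapsto|i,z\oplus\mathrm{name}(c_i)\rangle$.
All other operations are free.
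\end{assumption}

For example, $\mathcal C$ may consist of the normalized affine, convex quadratic, or second-order cone constraints with coefficients of a given bit length.
Our query bounds do not depend on the size of $\mathcal C$.

Write $[m]:=\{1,\dots,m\}$.
For $S\subseteq[m]$, let $f_S^*$ be the optimal value of~\eqref{eq.prob} with only the constraints in $S$ imposed, so that $f_S^*\leq f^*:=f^*_{[m]}$.
For $\eps\in(0,1/4]$, an \emph{$\eps$-solution} is a point $x\in X$ with $f(x)\leq f^*+\eps$ and $c_i(x)\leq\eps$ for all $i$.
Unmarked vector norms are Euclidean, $\eb_l$ is the $l$th coordinate vector, and $v_+:=\max\{v,0\}$.

\section{Quantum Active-Set Algorithm}\label{sec.algorithm}
Set $n:=d+1$ and $\eta:=\eps/4$.
We append the constraint $c\equiv0$ to the list and continue to write $m$ for its length.
For each member of $\mathcal C$, fix in advance a finite set of affine minorants.
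Denoting those of $c_i$ by $\{l_j:j\in J_i\}$, with the $J_i$ disjoint, we require
\begin{equation}\label{eq.minorants}
c_i-\eta\leq\max_{j\in J_i}l_j\leq c_i\ \text{ on }X,\qquad\|\nabla l_j\|_1\leq1 .
\end{equation}
An affine $c_i$ serves as its own single minorant.
For any other $c_i$, subgradient planes at a fine enough finite subset of the interior of $X$ will do.
Let $M$ bound the number of minorants of any member, and set $P:=2+\ln(nM)$.

As in the Topkis--Veinott subproblem~\cite{TV} used in~\cite{LMZ}, one scalar $\tau$ will control both the objective and the constraints.
With $y=(x,\tau)\in\R^n$, consider the inequalities
\begin{equation}\label{eq.rows}
\tfrac12\big(\eta f(x)+l_j(x)\big)\leq\tau\quad(j\in J_i,\ i\in[m]),\qquad x\in X,\qquad-1\leq\tau\leq50 .
\end{equation}
We call each of them a \emph{row}, write it as $a_j^Ty\leq b_j$, and denote its slack by $s_j(y):=b_j-a_j^Ty$.
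Every $a_j$ is nonzero and satisfies $\|a_j\|_1\leq2$.
The $2n$ bounds in~\eqref{eq.rows} are known.
We treat them as additional constraints, indexed by a set $\B$, with one row each.

Given shifts $g\in[0,2]^m$, extended by $g_i:=0$ for $i\in\B$, and a symmetric matrix $E\succ0$, define
\begin{equation}\label{eq.v}
r_j(y,E):=\frac{\|Ea_j\|}{s_j(y)},\qquad
v_i(y,E):=g_i+\frac1P\ln\sum_{j\in J_i}r_j(y,E)^P ,
\end{equation}
with $v_i:=\infty$ if some row in $J_i$ has nonpositive slack.
When $J_i$ has a single row, the inequality $v_i\geq-\delta_k$ is exactly~\eqref{eq.test}.

Our penalty is $\psi(v):=v_+^3/(1-v)$ for $v<1$ and $\psi(v):=\infty$ for $v\geq1$.
It is convex and nondecreasing, and it is $C^2$ on $(-\infty,1)$.
There the expansion $\psi(v)=\sum_{k\geq3}v_+^k$ gives
\begin{equation}\label{eq.psi}
\psi''(v)\geq2\psi'(v),\qquad\psi''(v)\geq6v_+,\qquad\text{and}\qquad\psi''(v)\leq7v_+\ \text{ if }v\leq\tfrac1{20}.
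\end{equation}
For $t\in\R$ and $S\subseteq[m]$, the subproblem is to minimize
\begin{equation}\label{eq.F}
F_{t,S}(y,E):=t\tau-\ln\det E+\sum_{i\in S\cup\B}\psi\big(v_i(y,E)\big).
\end{equation}

It remains to fix the parameters; we make no effort to optimize constants.
Let
\[
\kappa:=4000,\qquad q:=\ln(3m),\qquad t(\theta):=\frac{\sinh\theta}{\kappa},\qquad\Theta:=\operatorname{arsinh}\frac{2\kappa n}{\eta^2}.
\]
Let $L$ be the least positive integer with $2^L\geq28\kappa^3\sqrt n\,\Theta qL$, and set
\[
T:=2^L,\qquad\gamma:=\frac1{7\kappa^2qL},\qquad\theta_k:=-\Theta+\frac{2\Theta k}{T},\qquad\delta_k:=(\ell(k)+1)\gamma .
\]
Here $2^{\ell(k)}$ is the largest power of two dividing $k\geq1$, and $\ell(0):=L$.
These choices give
\begin{equation}\label{eq.params}
\theta_{k}-\theta_{k-1}\leq\frac{\gamma}{2\kappa\sqrt n},\quad
\Theta=O(\log(d/\eps)),\quad L=O(\log(dq\Theta)),\quad T=O(\sqrt d\,\Theta qL).
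\end{equation}

\begin{algorithm}[ht]
\caption{Active-Set Path-Following Method}\label{alg.main}
\DontPrintSemicolon
Draw $g_1,\dots,g_m$ independently from the density proportional to $e^{-qg}$ on $[0,1]$\;
Set $\A_0\gets\emptyset$\;
\For{$k=1,\dots,T$}{
Compute the minimizer $(y_k,E_k)$ of $F_{t(\theta_k),\A_{k-1}}$\nllabel{line.solve}\;
\If{$k<T$}{
Find and read all constraints $i\in[m]\setminus\A_{k-1}$ with $v_i(y_k,E_k)\geq-\delta_k$\nllabel{line.search}\;
Let $\A_k$ consist of $\A_{k-1}$ and the indices just found\;
}
}
Return the $x$-part of $y_T$ and the constraints in $\A:=\A_{T-1}$\;
\end{algorithm}

\subsection{Discussion of the algorithm}
Line~\ref{line.solve} of Algorithm~\ref{alg.main} involves only constraints that have already been read, so it makes no queries.
Line~\ref{line.search} is the only access to the input and the only quantum step.
Once $(y_k,E_k)$ is known, its test depends on nothing but $i$, $g_i$, and $c_i$, so it can be applied in superposition.

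The constraints that influence the subproblem are those with $v_i>0$.
The test also admits those with $-\delta_k\leq v_i\leq0$.
We will show that no $v_i$ changes by more than $\gamma\leq\delta_k$ in one step.
Every constraint is therefore read before it begins to matter, and the algorithm never has to repair a step.
Its iterates are those it would have computed had it read all $m$ constraints at the start.
In particular, they do not depend on the order in which constraints are discovered.

In the remainder of this section we suppose that line~\ref{line.search} is carried out without error.

\subsection{Analysis}
We first introduce local coordinates.
Fix $(y,E)$ with $F_{t,S}(y,E)<\infty$.
To $\xi=(h,Y)$, with $h\in\R^n$ and $Y$ symmetric, associate the pair
\begin{equation}\label{eq.chart}
\big(y+Eh,\ (Ee^{2Y}E)^{1/2}\big).
\end{equation}
This is a smooth parametrization of all pairs $(y',E')$ with $E'\succ0$.
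Put $\|\xi\|^2:=\|h\|^2+\|Y\|_F^2$.
We write $Dv_i[\xi]$ for the derivative of $v_i$ at the origin of these coordinates, and $Q$ for the Hessian form of $F_{t,S}$ there, with $Q(\xi):=Q(\xi,\xi)$.

The next proposition shows that, at a solution of the subproblem, $Q$ controls the change of each $v_i$, with a constant independent of $m$ and $d$.

\begin{proposition}\label{prop.center}
Let $t\in\R$, $S\subseteq[m]$, and $g\in[0,2]^m$.
Then $F_{t,S}$ has exactly one stationary point $(y,E)$, and this point is its minimizer.
At this point the following hold.
\begin{enumerate}
\item[(a)] If $y'=(x',\tau')$ satisfies all rows of the constraints in $S\cup\B$, then $t(\tau-\tau')\leq n$.
\item[(b)] The form $Q$ is positive definite, and $Q(\xi)\geq\sum_{i\in S\cup\B}\psi''(v_i)Dv_i[\xi]^2$.
\item[(c)] For every $i\in S\cup\B$, we have $|Dv_i[\xi]|\leq\kappa\sqrt{Q(\xi)}$.
\item[(d)] For every $\xi=(h,Y)$, we have $(|t|+1/\kappa)\,|\eb_n^TEh|\leq2\sqrt{nQ(\xi)}$.
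\end{enumerate}
\end{proposition}
\begin{proof}
Sums below run over $i\in S\cup\B$ and over the rows $j$ of these constraints.

\emph{Existence.}
The function $F_{t,S}$ is finite at $y=(0,2)$ with $E$ a small multiple of the identity.
Wherever it is finite, $\ln r_j\leq v_i<1$ for $j\in J_i$, so
\begin{equation}\label{eq.r}
\|Ea_j\|<e\,s_j(y).
\end{equation}
The rows of $\B$ thus keep $y$ and $E$ bounded, and each term of~\eqref{eq.F} is bounded below.
On a sublevel set each term is then also bounded above.
Hence $E$ stays away from the singular matrices, each $v_i$ stays away from $1$, and by~\eqref{eq.r} each slack stays away from $0$.
Sublevel sets are therefore compact.
A minimizer exists, and it is stationary because the domain is open.

\emph{Derivatives.}
Let $(y,E)$ be any stationary point.
For $j\in J_i$, define
\[
u_j:=\frac{Ea_j}{\|Ea_j\|},\quad
\pi_j:=\frac{r_j^P}{\sum_{j'\in J_i}r_{j'}^P},\quad
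w_j:=\psi'(v_i)\pi_j,\quad
\alpha_j:=u_j^TYu_j,\quad\beta_j:=r_ju_j^Th .
\]
At the point with coordinates $\lambda\xi$, the value of $\ln\det E$ has increased by $\lambda\operatorname{tr}Y$, and that of $\ln r_j$ has increased by
\begin{equation}\label{eq.ray}
\tfrac12\ln\big(u_j^Te^{2\lambda Y}u_j\big)-\ln(1-\lambda\beta_j).
\end{equation}
At $\lambda=0$, this expression has first derivative $\alpha_j+\beta_j$ and second derivative $2(\|Yu_j\|^2-\alpha_j^2)+\beta_j^2$.
Thus $Dv_i[\xi]=\sum_{j\in J_i}\pi_j(\alpha_j+\beta_j)$, and stationarity in $Y$ and $h$ reads
\begin{equation}\label{eq.stationary}
\sum_jw_ju_ju_j^T=I,\qquad t\eb_n+\sum_jw_j\frac{a_j}{s_j}=0 .
\end{equation}
Taking the trace gives $\sum_i\psi'(v_i)=\sum_jw_j=n$.
Claim (a) follows, because
\[
t(\tau-\tau')=\sum_jw_j\frac{s_j(y)-s_j(y')}{s_j(y)}\leq n .
\]
Let $V_i$ be the variance of $\alpha_j+\beta_j$ under the distribution $(\pi_j)_{j\in J_i}$.
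Differentiating a second time,
\begin{equation}\label{eq.Q}
Q(\xi)=\sum_i\Big(\psi''(v_i)Dv_i[\xi]^2+P\psi'(v_i)V_i\Big)
+\sum_jw_j\Big(2(\|Yu_j\|^2-\alpha_j^2)+\beta_j^2\Big).
\end{equation}
All terms are nonnegative, since $|\alpha_j|\leq\|Yu_j\|$.
This proves the inequality in (b).

\emph{A lower bound on $Q$.}
By~\eqref{eq.psi} and $P\geq2$, the first sum in~\eqref{eq.Q} is at least $2\sum_jw_j(\alpha_j+\beta_j)^2$.
We also have
\[
2(\alpha+\beta)^2+\tfrac12\beta^2-\tfrac25\alpha^2=\tfrac1{10}(4\alpha+5\beta)^2\geq0 .
\]
Using $|\alpha_j|\leq\|Yu_j\|$ and then~\eqref{eq.stationary}, we obtain
\[
Q(\xi)\geq\sum_jw_j\Big(\tfrac25\|Yu_j\|^2+\tfrac12\beta_j^2\Big)
=\tfrac25\|Y\|_F^2+\tfrac12\sum_jw_jr_j^2(u_j^Th)^2 .
\]
Suppose that $j\in J_i$ has $w_j>0$ and $r_j<e^{-3}$.
Then $v_i>0$, so $v_i-g_i>-2$ and $\pi_j=r_j^Pe^{-P(v_i-g_i)}<e^{-P}$.
The total weight of all such rows is at most $nMe^{-P}=e^{-2}<1/2$.
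By~\eqref{eq.stationary}, the rows with $r_j\geq e^{-3}$ therefore satisfy $\sum w_j(u_j^Th)^2\geq\|h\|^2/2$.
Since $4e^6<2000$, we conclude that
\begin{equation}\label{eq.strong}
Q(\xi)\geq\|\xi\|^2/2000,
\end{equation}
which completes (b).

By~\eqref{eq.r}, $|Dv_i[\xi]|\leq\|Y\|_F+e\|h\|\leq3\|\xi\|$, and (c) follows from~\eqref{eq.strong}.
For (d), applying~\eqref{eq.r} to the nearer bound on $\tau$ gives $\|E\eb_n\|<25.5e<70$.
Hence $|\eb_n^TEh|\leq70\sqrt{2000\,Q(\xi)}\leq\kappa\sqrt{Q(\xi)}$.
Moreover, \eqref{eq.stationary}, the Cauchy--Schwarz inequality, and~\eqref{eq.Q} give
\[
|t|\,|\eb_n^TEh|=\Big|\sum_jw_j\beta_j\Big|\leq\Big(n\sum_jw_j\beta_j^2\Big)^{1/2}\leq\sqrt{nQ(\xi)} .
\]
Together these two bounds prove (d).

\emph{Uniqueness.}
Diagonalizing $Y$ shows that the first term of~\eqref{eq.ray} is a log-sum-exp function of $\lambda$, so~\eqref{eq.ray} is convex in $\lambda$.
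Hence each $v_i$, and then $F_{t,S}$, is convex along every ray $\lambda\mapsto\lambda\xi$.
At $\lambda=0$ the first derivative of $F_{t,S}$ vanishes, and for $\xi\neq0$ the second is positive.
These rays reach every pair $(y',E')$.
Every stationary point is thus a strict global minimizer, so there is only one.
\end{proof}

We now consider the path obtained when all constraints are imposed.
Let $Z(\theta,g)$ be the minimizer of $F_{t(\theta),[m]}$.
For $i\in[m]$, let $v_i(\theta,g)$ be the value of $v_i$ at $Z(\theta,g)$, and set $\omega_i(\theta,g):=v_i(\theta,g)_+^{3/2}$.
The following lemma bounds the speed of this path.
It also shows that a weakly active constraint has little influence on its own value $v_i$.

\begin{lemma}\label{lem.path}
The functions $v_i$ are continuously differentiable on $\R\times[0,2]^m$, and the following hold.
\begin{enumerate}
\item[(a)] $|v_i(\theta,g)-v_i(\theta',g)|\leq2\kappa\sqrt n\,|\theta-\theta'|$ for every $i\in[m]$.
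\item[(b)] $\|\omega(\theta,g)-\omega(\theta',g)\|\leq2\sqrt n\,|\theta-\theta'|$.
\item[(c)] The derivative $\partial v_i/\partial g_i$ lies in $[0,1]$. It equals $1$ if $v_i\leq0$, and it is at least $1/2$ if $v_i\leq\gamma/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use the coordinates~\eqref{eq.chart} centered at $Z(\theta,g)$.
The objective is $C^2$ jointly in the coordinates and the parameters, and $Q$ is positive definite.
The implicit function theorem and the uniqueness in Proposition~\ref{prop.center} show that $Z$ is $C^1$.

Let $\dot\xi=(\dot h,\dot Y)$ be its derivative with respect to $\theta$.
Differentiating the stationarity condition gives $Q(\dot\xi,\xi)=-t'(\theta)\,\eb_n^TEh$ for all $\xi=(h,Y)$.
Here $0<t'(\theta)=\cosh(\theta)/\kappa\leq|t|+1/\kappa$.
Taking $\xi=\dot\xi$ and applying Proposition~\ref{prop.center}(d) yields $Q(\dot\xi)\leq4n$.
Claim (a) now follows from Proposition~\ref{prop.center}(c).
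For (b), we use~\eqref{eq.psi} and Proposition~\ref{prop.center}(b):
\[
\Big\|\frac{\partial\omega}{\partial\theta}\Big\|^2
=\sum_{i\in[m]}\tfrac94(v_i)_+Dv_i[\dot\xi]^2
\leq\sum_{i\in[m]}\psi''(v_i)Dv_i[\dot\xi]^2\leq4n .
\]

Next let $\xi'$ be the derivative of $Z$ with respect to $g_i$, and put $\zeta:=-Dv_i[\xi']$, so that $\partial v_i/\partial g_i=1-\zeta$.
Differentiating the stationarity condition gives $Q(\xi',\xi)=-\psi''(v_i)Dv_i[\xi]$, and hence $Q(\xi')=\psi''(v_i)\zeta$.
If $v_i\leq0$, then $\xi'=0$ and $\zeta=0$.
Otherwise $\psi''(v_i)>0$ and $\zeta\geq0$.
Parts (b) and (c) of Proposition~\ref{prop.center} then give
\[
\psi''(v_i)\zeta^2\leq\psi''(v_i)\zeta
\qquad\text{and}\qquad
\zeta^2\leq\kappa^2\psi''(v_i)\zeta .
\]
Thus $\zeta\leq\min\{1,\kappa^2\psi''(v_i)\}$.
If $v_i\leq\gamma/2$, then~\eqref{eq.psi} gives $\zeta\leq7\kappa^2\gamma/2\leq1/2$.
\end{proof}

\begin{theorem}[Correctness]\label{thm.correct}
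For every $g\in[0,1]^m$, Algorithm~\ref{alg.main} satisfies $(y_k,E_k)=Z(\theta_k,g)$ for $1\leq k\leq T$, and
\begin{equation}\label{eq.invariant}
v_i(\theta_k,g)<-\delta_k\qquad\text{for all }i\in[m]\setminus\A_k\text{ and }0\leq k<T .
\end{equation}
Its output $x$ is an $\eps$-solution, and in fact $f(x)\leq f^*_{\A}+\eps$.
\end{theorem}
\begin{proof}
We first prove~\eqref{eq.invariant} for $k=0$.
Write $Z(\theta_0,g)=(y,E)$.
Since $t(\theta_0)\leq-n$, Proposition~\ref{prop.center}(a) with $y'=(0,50)$ gives $\tau\geq49$.
Each coordinate of $y$ is therefore within distance $1$ of one of its bounds, and~\eqref{eq.r} gives $\|E\eb_l\|<e$ for all $l$.
For $i\in[m]$ and $j\in J_i$, it follows that $\|Ea_j\|\leq2e$, while $s_j(y)\geq48$.
Hence
\[
v_i(\theta_0,g)\leq1+\frac{\ln M}{P}+\ln\frac e{24}\leq3-\ln24<-\frac1{10}<-\delta_0 .
\]

Now suppose that~\eqref{eq.invariant} holds for $k-1$.
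By Lemma~\ref{lem.path}(a) and~\eqref{eq.params}, every $i\in[m]\setminus\A_{k-1}$ satisfies $v_i(\theta_k,g)<-\delta_{k-1}+\gamma\leq0$.
The penalties of these constraints vanish near $Z(\theta_k,g)$, so this point is stationary for $F_{t(\theta_k),\A_{k-1}}$.
By Proposition~\ref{prop.center}, it equals $(y_k,E_k)$.
If $k<T$, line~\ref{line.search} then establishes~\eqref{eq.invariant} for $k$.

Finally, write $y_T=(x,\tau)$, and let $x'$ attain $f_\A^*$.
The point $(x',\eta f_\A^*/2)$ satisfies all rows of the constraints in $\A\cup\B$.
Since $t(\theta_T)=2n/\eta^2$, Proposition~\ref{prop.center}(a) gives $2\tau\leq\eta f_\A^*+\eta^2$.
Because $(y_T,E_T)=Z(\theta_T,g)$, the point $y_T$ satisfies every row of~\eqref{eq.rows}, whether read or not.
Thus
\[
\eta f(x)+\max_{i\in[m]}\max_{j\in J_i}l_j(x)\leq\eta f_\A^*+\eta^2 .
\]
The maximum is nonnegative because of the appended zero constraint, so $f(x)\leq f_\A^*+\eta$.
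Since $|f|\leq1$ on $X$, the maximum is also at most $3\eta$.
By~\eqref{eq.minorants}, $c_i(x)\leq4\eta=\eps$ for all $i$.
\end{proof}

\section{Active-set identification}\label{sec.identification}
We now bound the number $K_k:=|\A_k\setminus\A_{k-1}|$ of constraints found at iteration $k$.
Lemma~\ref{lem.path}(b) does not do this directly, because a newly found constraint still has $\omega_i=0$.
However, a slightly larger $g_i$ would have made $\omega_i$ positive, and that larger value is almost as likely under an exponential distribution.

\begin{lemma}\label{lem.count}
For $1\leq k<T$, we have $\Ex K_k\leq4^{\ell(k)}/\gamma$. Consequently,
\begin{equation}\label{eq.sums}
\Ex\sum_{k=1}^{T-1}\sqrt{K_k}\leq\frac{TL}{\sqrt\gamma}
\qquad\text{and}\qquad
\Ex|\A|\leq\frac{T^2}{\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\ell:=\ell(k)$, $k':=k-2^\ell$, and $\rho:=\delta_k+\gamma$.
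Then $\ell(k')>\ell$, so $\rho\leq\delta_{k'}\leq(L+1)\gamma\leq1/q\leq1$.
A constraint found at iteration $k$ does not belong to $\A_{k'}$.
By Theorem~\ref{thm.correct}, it therefore satisfies
\begin{equation}\label{eq.event}
v_i(\theta_k,g)\geq-\delta_k\qquad\text{and}\qquad v_i(\theta_{k'},g)<-\rho .
\end{equation}
Let $\mathcal E_i$ be the set of $g\in[0,1]^m$ for which~\eqref{eq.event} holds.
For $g\in[0,2]^m$, define
\[
D_i(g):=\big(\omega_i(\theta_k,g)-\omega_i(\theta_{k'},g)\big)^2 .
\]
Lemma~\ref{lem.path}(b) and~\eqref{eq.params} give
\begin{equation}\label{eq.energy}
\sum_{i\in[m]}D_i(g)\leq4^\ell\gamma^2/\kappa^2\qquad\text{for every }g\in[0,2]^m .
\end{equation}

Take $g\in\mathcal E_i$ and increase $g_i$ by $\rho$, which keeps $g$ in $[0,2]^m$.
We apply Lemma~\ref{lem.path}(c) at both parameter values.
At $\theta_{k'}$, the value $v_i$ rises by at most $\rho$ and remains negative.
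At $\theta_k$, the first $\delta_k$ of the increase brings $v_i$ to at least $0$, and the remaining $\gamma$ brings it to at least $\gamma/2$.
Hence
\[
D_i(g+\rho\eb_i)\geq\gamma^3/8\qquad\text{for every }g\in\mathcal E_i .
\]

Let $\mu(g):=\prod_iqe^{-qg_i}$ be the exponential density on $[0,\infty)^m$.
It gives the cube $[0,1]^m$ mass at least $1-me^{-q}\geq1/2$, so the density used by the algorithm is at most $2\mu$.
Also $\mu(g)=e^{q\rho}\mu(g+\rho\eb_i)\leq e\,\mu(g+\rho\eb_i)$.
Therefore
\[
\Pr(\mathcal E_i)
\leq\frac{16e}{\gamma^3}\int_{\mathcal E_i}D_i(g+\rho\eb_i)\,\mu(g+\rho\eb_i)\,dg
\leq\frac{16e}{\gamma^3}\int_{[0,2]^m}D_i(g)\,\mu(g)\,dg .
\]
Summing over $i$ and using~\eqref{eq.energy}, we obtain $\Ex K_k\leq16e\,4^\ell/(\kappa^2\gamma)\leq4^\ell/\gamma$.

For each $\ell\in\{0,\dots,L-1\}$, exactly $T/2^{\ell+1}$ indices $k\in\{1,\dots,T-1\}$ have $\ell(k)=\ell$.
Summing over these classes proves both bounds in~\eqref{eq.sums}; for the first we use $\Ex\sqrt{K_k}\leq\sqrt{\Ex K_k}$.
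\end{proof}

To implement line~\ref{line.search}, we use the version of Grover search due to Boyer, Brassard, H{\o}yer, and Tapp~\cite{BBHT}, with a time-out.
Suppose that an unknown number $K$ of the $m$ indices are marked.
One \emph{attempt} of their procedure makes $O(\sqrt m)$ calls to the marking oracle and returns either a marked index or ``failure.''
If $K\geq1$, it succeeds with probability at least $1/2$, and its expected number of calls is $O(\sqrt{m/K})$.

\begin{theorem}[Query complexity]\label{thm.main}
Under Assumptions~\ref{assm.scale} and~\ref{assm.oracle}, there is a quantum algorithm that makes
\[
O\big(\sqrt{md}\,\Theta\,q^2L^{5/2}\big)=\Ot\big(\sqrt{md}\,\log(1/\eps)\big)
\]
queries and, with probability at least $2/3$, returns an $\eps$-solution $x$ of~\eqref{eq.prob} together with a set of constraints $\A$ such that $f(x)\leq f_\A^*+\eps$.
\end{theorem}
\begin{proof}
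In line~\ref{line.search}, mark the indices that pass the test and have not yet been found.
The marking oracle costs two queries, one to obtain $c_i$ and one to erase it.
Make repeated attempts, reading and unmarking each index that is returned.
Stop after $R:=\lceil\log_2(10m)\rceil$ consecutive failures.

Compare this with an ideal execution, which keeps trying while a marked index remains and then makes $R$ failed attempts.
In the ideal execution, line~\ref{line.search} is exact, so Theorem~\ref{thm.correct} and Lemma~\ref{lem.count} apply.
Given $g$, the expected cost of its $k$th search is
\[
O\Big(\sum_{K=1}^{K_k}\sqrt{m/K}+R\sqrt m\Big)=O\big(\sqrt{mK_k}+R\sqrt m\big).
\]
By~\eqref{eq.sums} and~\eqref{eq.params}, its expected total cost is
\[
O\big(\sqrt m\,T(L/\sqrt\gamma+R)\big)=O\big(\sqrt{md}\,\Theta\,q^2L^{5/2}\big).
\]

The ideal execution makes at most $m$ discoveries in total.
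The two executions agree unless one of these discoveries is preceded by $R$ consecutive failures while a marked index is present.
This has probability at most $m2^{-R}\leq1/10$.
We abort when the number of queries reaches ten times the bound on the expected cost.
By Markov's inequality, this adds at most $1/10$ to the failure probability.
\end{proof}

The matching lower bound is known~\cite{AGGW,AG}.
We include a short proof to confirm that it holds under our normalization and our notion of solution.

\begin{proposition}\label{prop.lower}
Let $m\geq2d$.
Any quantum algorithm that finds a $1/4$-solution of every linear program satisfying Assumption~\ref{assm.scale}, with probability at least $2/3$, makes $\Omega(\sqrt{md})$ queries.
\end{proposition}
\begin{proof}
We use the adversary theorem of Ambainis~\cite{Ambainis} in the following form.
Suppose that a relation joins inputs with different answers and gives every input at least $N$ partners.
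Let $N_{I,i}$ be the number of partners of $I$ that differ from $I$ at position $i$.
If $N_{I,i}N_{I',i}\leq N'$ whenever partners $I$ and $I'$ differ at $i$, then $\Omega(N/\sqrt{N'})$ queries are needed.

Let $f=0$, and form $d$ blocks of $b:=\lfloor m/d\rfloor\geq2$ positions each.
Block $l$ contains one constraint $\frac12(1-\sigma_lx_l)\leq0$ with $\sigma_l\in\{-1,1\}$.
All other constraints are identically zero.
A $1/4$-solution has $\sigma_lx_l\geq1/2$ for every $l$, so it determines the answer $\prod_l\sigma_l$.
Call two inputs partners if they differ in a single block, in which the nonzero constraint has changed both its position and its sign $\sigma_l$.
Then $N=d(b-1)$.
At a position where partners differ, one of them has the zero constraint, and the two counts are $1$ and $b-1$.
Thus $N'=b-1$, and the bound is $\Omega(d\sqrt{b-1})=\Omega(\sqrt{md})$.
\end{proof}

\section{Consequences of the Identification Bound}\label{sec.consequences}
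For a dense linear program, a row query can be simulated by $O(d)$ queries to individual entries.
Theorem~\ref{thm.main} then gives $\Ot(\sqrt m\,d^{3/2}\log(1/\eps))$ entry queries.
Up to logarithmic factors, this has the same dependence on $m$ and $d$ as the $\Omega(\sqrt m\,d^{3/2})$ lower bound of~\cite{AGGW}.

Under a Slater condition, the output can be made exactly feasible.

\begin{corollary}\label{cor.feasible}
Suppose that $\nu\in(0,1]$ is known and that some unknown $x^\circ\in X$ satisfies $c_i(x^\circ)\leq-\nu$ for all $i$.
Then $\Ot(\sqrt{md}\log(1/(\nu\eps)))$ queries suffice to find, with probability at least $2/3$, a feasible $x$ with $f(x)\leq f^*+\eps$.
\end{corollary}
\begin{proof}
Replace each $c_i$ by $\frac12(c_i+\nu\eps/4)$.
If $x^*$ solves~\eqref{eq.prob}, then $(1-\eps/4)x^*+(\eps/4)x^\circ$ satisfies the new constraints and has objective value at most $f^*+\eps/2$.
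Apply Theorem~\ref{thm.main} to the new problem with accuracy $\nu\eps/8$.
\end{proof}

Algorithm~\ref{alg.main} also has a classical implementation, since one pass over the constraints carries out line~\ref{line.search}.
We use the information-theoretic streaming model.
In each pass the pairs $(i,\mathrm{name}(c_i))$, of at most $B$ bits each, arrive one at a time.
Memory is the number of bits retained between consecutive arrivals, and the rule that updates them may be an arbitrary, nonuniform function.

\begin{corollary}\label{cor.stream}
In this model, a classical randomized algorithm produces the output of Theorem~\ref{thm.main} with probability at least $2/3$, using $\Ot(\sqrt d\log(1/\eps))$ passes and $\Ot(Bd\log^2(1/\eps))$ bits of memory.
\end{corollary}
\begin{proof}
Use one pass for each of the $T-1$ searches, and abort if more than $10T^2/\gamma$ constraints are found.
By~\eqref{eq.sums}, for each input a random $g$ avoids the abort with probability at least $9/10$.
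To avoid storing $g$, we use Newman's argument~\cite{Newman}.
There are at most $2^{mB}$ inputs.
Hoeffding's inequality and a union bound give a fixed list of $O(mB)$ shift vectors such that, for every input, at least two thirds of them avoid the abort.
The algorithm retains a uniformly random index into this list, the pass counter, and the constraints found so far, flagging those found in the current pass.
These data determine $(y_k,E_k)$ and hence the test in line~\ref{line.search}.
\end{proof}

Finally, the set $\A$ returned by either implementation can contain an exact combinatorial solution.

\begin{corollary}\label{cor.matching}
Consider a bipartite graph on $d\geq2$ vertices, given as a list of $m$ edges with integer weights in $[0,U]$, where $1\leq U\leq\mathrm{poly}(d)$.
With probability at least $2/3$, a maximum-weight matching can be found
\begin{enumerate}
\item[(a)] with $\Ot(\sqrt{md})$ quantum queries to the list; or
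\item[(b)] classically, in the model of Corollary~\ref{cor.stream}, with $\Ot(\sqrt d)$ passes and $\Ot(d)$ bits of memory.
\end{enumerate}
\end{corollary}
\begin{proof}
Give each vertex $u$ the price $p_u:=U(x_u+1)/2\in[0,U]$.
For the $i$th edge $\{u,u'\}$, with weight $W_i$, set $c_i(x):=(W_i-p_u-p_{u'})/(2U)$.
Let $f(x):=\frac1d\sum_ux_u$.
Assumption~\ref{assm.scale} holds, and $\sum_up_u=\frac{Ud}2(f(x)+1)$.

Let $\mathrm{OPT}(S)$ be the maximum weight of a matching that uses only edges in $S$.
Egerv\'ary's theorem~\cite[Chapter~17]{Schrijver} states that $\mathrm{OPT}(S)$ is the least total of nonnegative prices satisfying $c_i\leq0$ for all $i\in S$.
Capping prices at $U$ does not change this minimum, so $\mathrm{OPT}(S)=\frac{Ud}2(f_S^*+1)$.

Apply Theorem~\ref{thm.main} or Corollary~\ref{cor.stream} with $\eps=1/(2dU)$.
The resulting prices satisfy $\sum_up_u\leq\mathrm{OPT}(\A)+1/4$, and $W_i\leq p_u+p_{u'}+1/d$ on every edge.
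A matching has at most $d/2$ edges, so
\[
\mathrm{OPT}([m])\leq\sum_up_u+\tfrac12\leq\mathrm{OPT}(\A)+\tfrac34 .
\]
Both optima are integers.
Hence a maximum-weight matching among the edges in $\A$ is optimal for the whole graph.
\end{proof}

\section{Conclusion}
We showed that a linear or convex program with $m$ constraints and $d$ variables can be solved to accuracy $\eps$ with $\Ot(\sqrt{md}\log(1/\eps))$ quantum queries to its constraints, which is optimal up to logarithmic factors.
The method estimates the active set on an enlarged trust region.
A random enlargement for each constraint keeps the estimate small, and a dyadic enlargement over time gathers the discoveries into batches suited to quantum search.

Two questions are left open.
The first concerns running time: our algorithm solves its subproblems exactly and accesses $m$ random shifts in superposition, and we have not analyzed a gate-efficient implementation.
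The second is whether the factor $\log(1/\eps)$ can be removed.
That would extend the result to the exact solution of linear programs regardless of their bit length.

\end{document}
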